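# The divergence of spectral sums on stratified groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study almost everywhere convergence of the spectral partial sums of a sub-Laplacian $\mathcal L$ on a stratified Lie group. We show that Carleson's theorem fails in this setting: already on a seven-dimensional group of step two, the partial sums of some square integrable function diverge almost everywhere. On the unitriangular groups of size at least seven, we show that the sufficient condition $\log(2+\mathcal L)f\in L^2$ of Meaney, Müller and Prestini is optimal.

## 1 Introduction

Let $N_n$ be the group of real upper triangular $n\times n$ matrices with ones on the diagonal. Let $X_j$ be the left-invariant vector field determined by the matrix unit in position $(j,j+1)$. The sub-Laplacian of $N_n$ and its spectral partial sums are
$$
\mathcal L=-\sum_j X_j^2,\qquad S_Rf=\mathbf 1_{[0,R]}(\mathcal L)f. \tag{1.1}
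$$
The same definitions make sense on every stratified group. On $\mathbb R^r$ they give the spherical partial Fourier integrals.

By the spectral theorem, $S_Rf\to f$ in $L^2$ as $R\to\infty$. Luzin's problem asks whether the convergence also holds almost everywhere for every $f\in L^2$. For $N_2=\mathbb R$ it does, by Carleson's theorem [Car]. For general groups, the best result we know of requires a logarithm of smoothness.

**Theorem 1.1** ([MMP]). *Let $\mathcal L$ be a sub-Laplacian on a stratified group. If $\log(2+\mathcal L)f\in L^2$, then $S_Rf\to f$ almost everywhere.*

We show that Luzin's problem has a negative answer on stratified groups, and that the logarithm in Theorem 1.1 cannot be reduced. By a *weight* we mean a nondecreasing function $w:[0,\infty)\to[1,\infty)$.

**Theorem 1.2.** *For $n\ge5$ there is $f\in L^2(N_n)$ such that*
$$
\limsup_{R\to\infty}|S_Rf(x)|=\infty\quad\text{for almost every }x. \tag{1.2}
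$$
*For $n\geq7$ and any weight $w$, the sums $S_Rf$ converge almost everywhere for every $f$ with $w(\mathcal L)f\in L^2(N_n)$ if and only if*
$$
\liminf_{\lambda\to\infty}\frac{w(\lambda)}{\log\lambda}>0 .
$$

**Remark 1.3.** Our constructions do not apply to $\mathbb R^r$ with $r\geq2$, to the Heisenberg groups, or to groups of Heisenberg type. We make no claim about Luzin's problem there. In step two we prove divergence but do not determine the optimal weight.

Theorem 1.2 follows from two statements about wider classes of groups, which we now formulate.

### 1.1 Stratified groups and formulation of the results

A *stratified group* is a simply connected nilpotent Lie group $G$ whose Lie algebra has a decomposition $\mathfrak g=\mathfrak g_1\oplus\dots\oplus\mathfrak g_s$ with $[\mathfrak g_1,\mathfrak g_k]=\mathfrak g_{k+1}$, where $\mathfrak g_{s+1}=0$. The number $s$ is its step. We regard a basis $X_1,\dots,X_r$ of $\mathfrak g_1$ as part of the data, declare it orthonormal, and define $\mathcal L$ and $S_R$ by (1.1).

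We use the following standard facts, see [Fo].

- Haar measure is bi-invariant. The dilations $\delta_\rho$ multiply it by $\rho^D$, where $D$ is the homogeneous dimension.
- The operator $\mathcal L$ is essentially self-adjoint on $C_c^\infty(G)$, commutes with left translations, and is homogeneous of degree two.
- The operator $\mathcal L$ is subelliptic. Hence $S_Rf$ is smooth for $f\in L^2$, and $S_Rf(x)$ is defined at every point.

We say that $G$ *covers* a stratified group $G'$, with basis $X'_1,\dots,X'_{r'}$, if there is a Lie algebra homomorphism sending $X_j$ to $X_j'$ for $j\le r'$ and to $0$ for $j>r'$. Let $N_n^{(s)}$ be the quotient of $N_n$ by the strata of order greater than $s$. It is covered by $N_m$ for every $m\ge n$. It is also covered by every free nilpotent group of rank at least $n-1$ and step at least $s$.

**Theorem 1.4.** *Suppose that $G$ covers $N_7^{(3)}$, and let $w$ be a weight with $\liminf_{\lambda\to\infty}w(\lambda)/\log\lambda=0$. Then:*

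1. *there is $f$ with $w(\mathcal L)f\in L^2(G)$ for which (1.2) holds;*
2. *there is $f\in L^2(G)$ for which $\limsup_{R\to\infty}|S_Rf(x)|/w(R)=\infty$ almost everywhere.*

The second result depends only on the first two strata. For $\mu\in\mathfrak g_2^*$, define a skew-symmetric map $J_\mu$ of $\mathfrak g_1=\mathbb R^r$ by
$$
\langle J_\mu x,x'\rangle=\mu([x,x']).
$$
The matrix $iJ_\mu$ is Hermitian on $\mathbb C^r$.

**Definition 1.5.** The group has a *conical crossing* if there is $\mu_0\in\mathfrak g_2^*$ such that:

- $J_{\mu_0}$ is invertible;
- $iJ_{\mu_0}$ has an eigenvalue $b_0>0$ whose eigenspace $V$ is two-dimensional;
- the compressions to $V$ of the matrices $iJ_\mu$, $\mu\in\mathfrak g_2^*$, form a real vector space of dimension at least three.

**Theorem 1.6.** *If $G$ covers a group with a conical crossing, then (1.2) holds for some $f\in L^2(G)$.*

**Corollary 1.7.** *There is $f\in L^2$ satisfying (1.2) on the seven-dimensional group $N_5^{(2)}$, and on every free nilpotent group of rank at least four and step at least two. Theorem 1.4 applies to every free nilpotent group of rank at least six and step at least three.*

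*Proof of Theorem 1.2 and Corollary 1.7.* On $N_5^{(2)}$, use the coordinates $\mu_j=\mu([X_j,X_{j+1}])$, $j=1,2,3$, and take $\mu_0=(1,0,1)$. Then $J_{\mu_0}$ is invertible. The eigenspace of $iJ_{\mu_0}$ for the eigenvalue $1$ has the orthonormal basis $(X_1+iX_2)/\sqrt2$, $(X_3+iX_4)/\sqrt2$. In this basis the compression of $iJ_\mu$ is
$$
\begin{pmatrix}\mu_1&-\mu_2/2\\-\mu_2/2&\mu_3\end{pmatrix}.
$$
Thus $N_5^{(2)}$ has a conical crossing. The divergence assertions follow from Theorems 1.4 and 1.6, and the convergence assertion follows from Theorem 1.1. ∎

### 1.2 Related literature

The logarithm in Theorem 1.1 comes from the Rademacher–Menshov inequality, which holds for every orthogonal system. Menshov [Me] showed that it is sharp for general systems, using an example built from the Hilbert matrix; see also [KS]. For spherical Fourier integrals, convergence under logarithmic smoothness was studied in [CS, CMP]. Meaney, Müller and Prestini [MMP] proved Theorem 1.1 for sub-Laplacians on all connected Lie groups. We know of no earlier example on a stratified group showing that some smoothness beyond $L^2$ is needed.

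Much more is known when $S_R$ is replaced by Bochner–Riesz means of positive order. We refer to [CRV] for Euclidean space, [MaMe] for stratified groups, [GM] for Heisenberg groups, and [HM] for groups of Heisenberg type. Singularities of the eigenvalues of $J_\mu$ are a familiar difficulty in multiplier theorems on groups of step two [MaMü]. In Theorem 1.6 they cause the divergence.

Several of our tools are classical. The passage from a representation to the group is a form of transference [Cal, CW]. The passage from a maximal lower bound to almost everywhere divergence is Stein's argument [St]. The tree construction in Appendix A follows Karagulyan [Kar], who adapted the rearrangement of the Haar system in [NU] to directional Hilbert transforms. The change of sign of an eigenvector used in Section 3 is an instance of the geometric phase [Be]. Our contribution is to find these mechanisms, and Menshov's example, inside a fixed sub-Laplacian.

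### 1.3 A high level view of the proof

Let $\mathcal H$ be the Hilbert transform on the line. The spectral projections of the self-adjoint operator $\mathcal Ht\mathcal H^{-1}$ are $\mathcal H\mathbf 1_{t\le R}\mathcal H^{-1}$. Applied to a smooth function, such a projection generally produces a logarithmic singularity at $t=R$. With $M$ evenly spaced values of $R$, each point of an interval can select a projection of size $\log M$. This is a continuous version of Menshov's example.

To prove Theorem 1.4, we reproduce this operator approximately. In a suitable representation, $\mathcal L$ becomes a two-dimensional harmonic oscillator coupled weakly to a further variable $t$. A triple eigenvalue of the oscillator splits into three bands, which are functions of the frequency $p$ dual to $t$. To first order, the middle band is constant. Its eigenvector, however, changes sign between $p=-\infty$ and $p=+\infty$, and one of its components is $p/\sqrt{1+p^2}$. This component plays the role of $\mathcal H$. A still weaker linear potential in $t$ then orders the states of the band by position. All scales involved are powers of $M$, which gives the sharp weight.

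For Theorem 1.6 we use a different band. Near a conical crossing, and along a suitable plane of central frequencies, one eigenvalue behaves like $|m|-m_1$. Each of its positive values is approximately attained on arbitrarily large squares of frequencies. This leaves room to place the Haar system in a divergent order.

### 1.4 Glossary

Constants $c,C>0$ depend only on the group and on fixed cutoff functions. Unmarked norms are $L^2$ norms. We write $\|h\|_{2,\infty}=\sup_{\tau>0}\tau\,|\{|h|>\tau\}|^{1/2}$, and use repeatedly that
$$
\|h_1\|_{2,\infty}\ge\tfrac12\|h_2\|_{2,\infty}-\|h_1-h_2\|. \tag{1.3}
$$

| Symbol | Ref. | Meaning |
|---|---|---|
| $Y,\ A_j,\ P$ | Section 2.1 | A model space, and the images of $X_j$ and $\mathcal L$ |
| $\Lambda,\ Q$ | Definition 2.1 | The size of a maximal function, and a bound on all scales used |
| $\mathcal R,\ d$ | Definition 2.1 | The spectral thresholds, and their distance from the energies |
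| $D_t,\ \langle p\rangle$ | Section 3 | $-i\partial_t$ and $(1+p^2)^{1/2}$ |

## 2 The course of the proof

In this section we prove Theorems 1.4 and 1.6, using two constructions that are carried out in Sections 3 and 4.

### 2.1 Models and approximate eigenfunctions

Let $Y=\mathbb R^a\times\mathbb T^b$, equipped with a constant multiple of Lebesgue measure. A *model* of $G$ on $Y$ is a family of operators
$$
A_j=V_j+iq_j,\qquad 1\le j\le r,
$$
such that $X_j\mapsto A_j$ extends to a Lie algebra homomorphism. Here $V_j$ is a real divergence-free vector field and $q_j$ is a real function. We require $q_j$ and the coefficients of $V_j$ to be affine functions of the variables in $\mathbb R^a$. We set $P=-\sum_jA_j^2$.

A model integrates to a unitary representation of the form
$$
(\pi(g)u)(y)=\gamma(g,y)\,u(y\cdot g),\qquad |\gamma|=1, \tag{2.1}
$$
where $y\mapsto y\cdot g$ preserves measure. To see this, add a real coordinate $\omega$. The fields $V_j+q_j\partial_\omega$ are affine on $\mathbb R^{a+b+1}$. Since $G$ is simply connected, they generate a right action of $G$ by affine maps. This action commutes with translations in the last $b+1$ variables, and applying it to the functions $e^{i\omega}u(y)$ gives (2.1). For $u$ in the Schwartz class $\mathcal S(Y)$,
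$$
X_j\bigl(g\mapsto\pi(g)u\bigr)=\pi(g)A_ju. \tag{2.2}
$$

If $G$ covers $G'$, then every model of $G'$ is a model of $G$ with the same operator $P$.

**Definition 2.1.** Let $\Lambda,Q\ge1$. A *$(\Lambda,Q)$-system* for $G$ consists of a model, functions $u_1,\dots,u_N\in\mathcal S(Y)$, energies $E_1,\dots,E_N$, a finite set $\mathcal R\subset[Q^{-1},Q]$ and a number $d\ge Q^{-1}$, with the following properties.

(a) The numbers $N$, $|\mathcal R|$ and $\|u_l\|$ are at most $Q$. Each $E_l$ lies between $\min\mathcal R$ and $\max\mathcal R$, at distance at least $d$ from $\mathcal R$.

(b) $\displaystyle\sum_l\|(P-E_l)u_l\|\le d/|\mathcal R|$.

(c) $\displaystyle\Bigl\|\sum_lu_l\Bigr\|\le1$ and $\displaystyle\Bigl\|\max_{R\in\mathcal R}\Bigl|\sum_{E_l\le R}u_l\Bigr|\Bigr\|_{2,\infty}\ge\Lambda$.

A $(\Lambda,Q)$-system remains one when $Q$ is increased. The two constructions are as follows.

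**Proposition 2.2.** *For every sufficiently large integer $M$, the group $N_7^{(3)}$ has a $(c\log M,M^{92})$-system.*

**Proposition 2.3.** *A group with a conical crossing has $(\Lambda,Q)$-systems with $\Lambda$ arbitrarily large.*

### 2.2 Lifting to the group

Fix a compact neighborhood $B$ of the identity such that $\delta_\rho B$ increases to $G$ as $\rho\to\infty$. Normalize Haar measure so that $|B|=1$.

**Lemma 2.4.** *Suppose that $G$ has a $(\Lambda,Q)$-system with $\Lambda\ge C$. Then there are a finite set $\mathcal R'\subset[Q^9,Q^{11}]$, a function $h\in L^2(G)$, a measurable set $A\subset B$ and $\tau>0$ such that*
$$
\|h\|=1,\qquad h=(S_{\max\mathcal R'}-S_{\min\mathcal R'})h,
$$
*and*
$$
\max_{R\in\mathcal R'}|S_Rh|>\tau\ \text{ on }A,\qquad \tau^2|A|\ge c\Lambda^2 .
$$

*Proof.* Fix $\chi\in C_c^\infty(G)$ equal to $1$ on $B$. Put $\rho=Q^5$ and $\chi_\rho=\chi\circ\delta_{1/\rho}$, and define
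$$
F_l(g,y)=\chi_\rho(g)\,(\pi(g)u_l)(y).
$$
We give $G\times Y$ the measure $\rho^{-D}dg\,dy$, and let $\mathcal L$ and $S_R$ act in the variable $g$. By (2.2),
$$
(\mathcal L-E_l)F_l=\chi_\rho\,\pi(g)(P-E_l)u_l-2\sum_j(X_j\chi_\rho)\,\pi(g)A_ju_l+(\mathcal L\chi_\rho)\,\pi(g)u_l .
$$
Properties (a) and (b) give $\sum_j\|A_ju_l\|^2=\langle Pu_l,u_l\rangle\le2Q^3$. Since $\pi$ is unitary and $d/|\mathcal R|\ge Q^{-2}$,
$$
\sum_l\|(\mathcal L-E_l)F_l\|\le\frac{Cd}{|\mathcal R|}+\frac{CQ^{5/2}}{\rho}\le\frac{Cd}{|\mathcal R|}. \tag{2.3}
$$
For $R\in\mathcal R$, the spectral theorem and (a) give
$$
\|S_RF_l-\mathbf 1_{\{E_l\le R\}}F_l\|\le d^{-1}\|(\mathcal L-E_l)F_l\|. \tag{2.4}
$$

Set $F=(S_{\max\mathcal R}-S_{\min\mathcal R})\sum_lF_l$. By (c), $\|F\|\le C$. Summing (2.4) over $l$ and $R$ and using (2.3), we obtain
$$
\Bigl\|\max_{R\in\mathcal R}\Bigl|S_RF-\sum_{E_l\le R}F_l\Bigr|\Bigr\|\le C .
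$$
By (2.1), the restriction of $\max_R|\sum_{E_l\le R}F_l|$ to $\delta_\rho B\times Y$ has the same distribution function as the maximal function in (c). Hence, by (1.3), the restriction of $\max_R|S_RF|$ to this set has weak norm at least $\Lambda/2-C\ge\Lambda/3$.

There is therefore $\tau_0>0$ such that the sets
$$
A_y=\Bigl\{g\in\delta_\rho B:\max_{R\in\mathcal R}|S_RF(g,y)|>\tau_0\Bigr\}
$$
satisfy
$$
\int_Y\tau_0^2|A_y|\,dy>c\Lambda^2\int_Y\|F(\cdot,y)\|^2_{L^2(G)}\,dy .
$$
Choose $y$ for which the same strict inequality holds between the integrands. Then $F(\cdot,y)\neq0$. Let $h$ be the normalization of $g\mapsto F(\delta_\rho g,y)$, let $A=\delta_{1/\rho}A_y$, and let $\mathcal R'=\rho^2\mathcal R$. The conclusions follow from the homogeneity of $\mathcal L$. ∎

### 2.3 Random translations

**Proposition 2.5.** *Let $w$ be a weight. Suppose that $G$ has $(\Lambda_k,Q_k)$-systems with*
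$$
Q_k\to\infty,\qquad \Lambda_k/w(Q_k^{11})\to\infty .
$$
*Then both conclusions of Theorem 1.4 hold for $G$ and $w$.*

*Proof.* Let $K_k=(\delta_kB)B^{-1}$. After passing to a subsequence of the systems, we may assume that
$$
Q_{k+1}^9>Q_k^{11},\qquad \Lambda_k\ge4^k|K_k|^{1/2}w_k,\quad\text{where }w_k=w(Q_k^{11}),
$$
and that Lemma 2.4 applies for every $k$. Let $\mathcal R_k,h_k,A_k,\tau_k$ be given by that lemma, and put
$$
n_k=\lceil|K_k|/|A_k|\rceil\le2|K_k|/|A_k| .
$$
Let $g_{k,i}$ be uniformly distributed in $K_k$ and let $\varepsilon_{k,i}$ be random signs, all independent. Define
$$
H_k(x)=\tau_k^{-1}\sum_{i=1}^{n_k}\varepsilon_{k,i}\,h_k(g_{k,i}^{-1}x).
$$
Then
$$
\mathbb E\|H_k\|^2=\frac{n_k}{\tau_k^2}\le\frac{C|K_k|}{\Lambda_k^2}\le\frac{C}{16^kw_k^2}. \tag{2.5}
$$

Fix $x\in\delta_kB$. The set $xA_k^{-1}$ is contained in $K_k$ and has measure $|A_k|$. So, with probability at least $1-e^{-1}$, some $i$ satisfies $g_{k,i}^{-1}x\in A_k$. Condition on the translations, and on this event choose $i$ and $R\in\mathcal R_k$ with $|S_Rh_k(g_{k,i}^{-1}x)|>\tau_k$. Reversing $\varepsilon_{k,i}$ changes $S_RH_k(x)$ by more than $2$. Thus at least one of the two signs gives $|S_RH_k(x)|>1$, and
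$$
\mathbb P\Bigl(\max_{R\in\mathcal R_k}|S_RH_k(x)|>1\Bigr)\ge\frac14 .
$$
These events are independent for different $k$. By the second Borel–Cantelli lemma and Fubini's theorem, almost surely they occur infinitely often for almost every $x\in G$. By (2.5), almost surely $\sum_k4^kw_k^2\|H_k\|^2<\infty$. Fix a realization with both properties.

The functions $H_k$ have disjoint spectral supports, contained in $(\min\mathcal R_k,\max\mathcal R_k]$. Hence $f=\sum_k2^kH_k$ satisfies $w(\mathcal L)f\in L^2$, and
$$
S_Rf-S_{\min\mathcal R_k}f=2^kS_RH_k\qquad(R\in\mathcal R_k).
$$
For almost every $x$ we conclude that $\max_{R\in\mathcal R_k}|S_Rf(x)|>2^{k-1}$ for infinitely many $k$. This is the first conclusion. For the second, take $f=\sum_k2^kw_kH_k\in L^2$ and use that $w\le w_k$ on $\mathcal R_k$. ∎

*Proof of Theorem 1.4.* Choose $\lambda_k\to\infty$ with $w(\lambda_k)/\log\lambda_k\to0$. Let $M_k$ be the largest integer with $(M_k^{92})^{11}\le\lambda_k$. Then $\log M_k\ge c\log\lambda_k$ for large $k$, so the systems of Proposition 2.2 satisfy the hypothesis of Proposition 2.5. ∎

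*Proof of Theorem 1.6.* Combine Proposition 2.3 with Proposition 2.5 for $w\equiv1$. ∎

## 3 A flat band

In this section we prove Proposition 2.2.

### 3.1 The model

Let $0<\eta<1$. On $Y=\mathbb R^4$, with coordinates $(x_1,x_2,t_1,t_2)$, set
$$
\begin{aligned}
A_1&=i\bigl(\tfrac1{2\eta}+\eta^6t_1\bigr),& A_2&=x_1\partial_{t_1},& A_3&=\partial_{x_1},\\
A_4&=\partial_{x_2}+2i\eta^2x_1,& A_5&=x_2\partial_{t_2},& A_6&=i\bigl(\tfrac1{2\eta}-\eta^6t_2\bigr).
\end{aligned}
$$
We have $[A_j,A_k]=0$ for $|j-k|\ge2$. The brackets $[A_j,A_{j+1}]$, for $j=1,\dots,5$, are
$$
-i\eta^6x_1,\qquad-\partial_{t_1},\qquad2i\eta^2,\qquad\partial_{t_2},\qquad-i\eta^6x_2 ,
$$
and each commutes with $A_j$ and $A_{j+1}$. These are the Serre relations, which present the Lie algebra of $N_7$ [Kac, Theorem 9.11]. All brackets of length three are scalars, so longer brackets vanish. We therefore have a model of $N_7^{(3)}$.

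Introduce the coordinates
$$
s=t_1+t_2,\qquad t=\eta^2(t_1-t_2),
$$
and give $Y$ the measure $dx\,ds\,dt$. Then $D_{t_1}=D_s+\eta^2D_t$ and $D_{t_2}=D_s-\eta^2D_t$. Expanding the squares gives
$$
e^{-is}Pe^{is}=\frac1{2\eta^2}+H+\eta^2W+\eta^3t+Z, \tag{3.1}
$$
where
$$
H=-\Delta_x+|x|^2,\qquad W=2(x_1^2-x_2^2)D_t+4x_1D_{x_2},
$$
and
$$
Z=|x|^2\bigl(2D_s+D_s^2+\eta^4D_t^2\bigr)+2\eta^2(x_1^2-x_2^2)D_sD_t+4\eta^4x_1^2+\tfrac12\bigl(\eta^{12}s^2+\eta^8t^2\bigr). \tag{3.2}
$$

### 3.2 The middle band

Let $h_{ab}$ be the normalized Hermite functions on $\mathbb R^2$, so that $Hh_{ab}=(2a+2b+2)h_{ab}$. Let $\Pi$ be the projection onto the eigenspace of $H$ for the eigenvalue $6$. This space has the orthonormal basis
$$
h_0=h_{11},\qquad h_\pm=(h_{20}\pm h_{02})/\sqrt2 .
$$
Write $a_j=(x_j+\partial_{x_j})/\sqrt2$. Keeping only the terms of $W$ that preserve the eigenspaces of $H$, we find that $\Pi W$ acts on the range of $\Pi$ as
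$$
2(a_1^*a_1-a_2^*a_2)D_t-2i(a_1^*a_2-a_1a_2^*).
$$
After a Fourier transform in $t$, with dual variable $p$, this gives
$$
\Pi Wh_0=-4ih_-,\qquad\Pi Wh_+=4ph_-,\qquad\Pi Wh_-=4(ih_0+ph_+). \tag{3.3}
$$
Define the unit vector
$$
v(p)=\frac{ph_0+ih_+}{\langle p\rangle}.
$$
By (3.3),
$$
\Pi Wv(p)=0,\qquad iv'(p)=\frac{ih_0+ph_+}{\langle p\rangle^3}=\frac{\Pi Wh_-}{4\langle p\rangle^3}. \tag{3.4}
$$

For $\varphi\in C_c^\infty((0,1))$, define functions of $(x,t)$ by
$$
\begin{aligned}
U_0&=v(D_t)\varphi,& U_1&=-\tfrac14h_-\,\langle D_t\rangle^{-3}\varphi,\\
U_2&=-(H-6)^{-1}(1-\Pi)WU_0,& U_3&=-(H-6)^{-1}(1-\Pi)WU_1 .
\end{aligned}
$$
Fix $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$, and set
$$
\mathcal U_0\varphi=e^{is}\eta^2\chi(\eta^4s)\,U_0,\qquad
\mathcal U\varphi=e^{is}\eta^2\chi(\eta^4s)\,(U_0+\eta U_1+\eta^2U_2+\eta^3U_3).
$$
Both maps are linear and take values in $\mathcal S(Y)$. Moreover $\|\mathcal U_0\varphi\|=\|\chi\|\,\|\varphi\|$. Let $E_*=\frac1{2\eta^2}+6$. The next lemma says that $\mathcal U$ nearly intertwines $P$ with multiplication by $E_*+\eta^3t$.

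**Lemma 3.1.** *For all $\varphi\in C_c^\infty((0,1))$ and $\xi\in[0,1]$,*
$$
\|\mathcal U\varphi-\mathcal U_0\varphi\|\le C\eta\|\varphi\|_{H^3}, \tag{3.5}
$$
$$
\|(P-E_*-\eta^3\xi)\,\mathcal U\varphi\|\le C\eta^3\|(t-\xi)\varphi\|+C\eta^4\|\varphi\|_{H^3}. \tag{3.6}
$$

*Proof.* Each $U_i$ is a finite sum of terms $h_{ab}(x)\,m(D_t)\varphi$. The symbols $m$ do not depend on $\eta$, and they and their derivatives are $O(\langle p\rangle)$. Since $\varphi$ is supported in $[0,1]$, the functions
$$
m(D_t)\varphi,\quad D_t^km(D_t)\varphi,\quad t^km(D_t)\varphi\qquad(k=1,2)
$$
have norm at most $C\|\varphi\|_{H^3}$. This proves (3.5).

Each derivative of $\chi(\eta^4s)$ produces a factor $\eta^4$, and $\eta^{12}s^2\le C\eta^4$ on its support. By (3.2), the contribution of $Z$ to (3.6) is therefore at most $C\eta^4\|\varphi\|_{H^3}$.

Next, $(H-6)U_0=(H-6)U_1=0$. Up to an error of norm at most $C\eta^4\|\varphi\|_{H^3}$, the function
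$$
\bigl(H-6+\eta^2W+\eta^3(t-\xi)\bigr)(U_0+\eta U_1+\eta^2U_2+\eta^3U_3)
$$
thus equals
$$
\eta^2\bigl[(H-6)U_2+WU_0\bigr]+\eta^3\bigl[(H-6)U_3+WU_1+(t-\xi)U_0\bigr].
$$
The first bracket is $\Pi WU_0$, which vanishes by (3.4). The second is $\Pi WU_1+(t-\xi)U_0$. Multiplication by $t$ becomes $i\partial_p$ under the Fourier transform, so
$$
(t-\xi)U_0=v(D_t)\bigl((t-\xi)\varphi\bigr)+iv'(D_t)\varphi .
$$
By (3.4), $\Pi WU_1=-iv'(D_t)\varphi$. The second bracket is therefore $v(D_t)((t-\xi)\varphi)$, whose norm is $\|(t-\xi)\varphi\|$. Together with (3.1), this proves (3.6). ∎

### 3.3 The logarithmic lower bound

Fix a nonnegative $\phi\in C_c^\infty((\frac14,\frac34))$ with integral $1$. For integers $0\le k\le M$, set
$$
\Phi_k(t)=\sum_{j=0}^{k-1}\phi(Mt-j).
$$

**Lemma 3.2.** *For large $M$, uniformly in $\eta$,*
$$
\Bigl\|\max_{0\le k\le M}|\mathcal U_0\Phi_k|\Bigr\|_{2,\infty}\ge c\log M .
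$$

*Proof.* The convolution kernel of $\langle D_t\rangle^{-1}$ is the Bessel potential
$$
g(t)=\frac1\pi\int_1^\infty\frac{e^{-|t|u}}{\sqrt{u^2-1}}\,du .
$$
It is positive and has integral $1$. For $t>0$,
$$
-g'(t)=\frac1\pi\int_1^\infty\frac{ue^{-tu}}{\sqrt{u^2-1}}\,du\ge\frac{e^{-t}}{\pi t}. \tag{3.7}
$$
We have
$$
v(D_t)\Phi_k=-i\,(g*\Phi_k)'(t)\,h_0(x)+i\,(g*\Phi_k)(t)\,h_+(x).
$$
The second term is bounded by $C$, because $0\le\Phi_k\le C$.

Let $M/2\le k<M$ and $t\in[k/M,(k+1)/M]$. The support of $\Phi_k$ lies strictly to the left of $t$, and each of its bumps has integral $1/M$. By (3.7),
$$
|(g*\Phi_k)'(t)|\ge\frac1{e\pi}\sum_{j=0}^{k-1}\frac1{k+1-j}\ge c\log M .
$$
Also $|h_0|\ge c$ on $[1,2]^2$. Thus $\max_k|\mathcal U_0\Phi_k|\ge c\eta^2\log M$ whenever
$$
x\in[1,2]^2,\qquad t\in[\tfrac34,1],\qquad s\in[0,\eta^{-4}].
$$
This set has measure $\eta^{-4}/4$, and the lemma follows. ∎

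*Proof of Proposition 2.2.* Take $\eta=M^{-30}$ and $L=M^6$. We cut $\Phi_M$ into pieces much narrower than $1/M$. Fix a nonnegative $\zeta\in C_c^\infty((-1,1))$ with $\sum_{l\in\mathbb Z}\zeta(\cdot-l)=1$, and put
$$
\varphi_l(t)=\Phi_M(t)\,\zeta(Lt-l),\qquad\xi_l=l/L .
$$
We keep only the indices with $\varphi_l\ne0$. For large $M$ these satisfy $\xi_l\in(0,1)$ and $\operatorname{dist}(\xi_l,M^{-1}\mathbb Z)\ge1/(8M)$. In particular there are at most $L$ of them, and
$$
\sum_{\xi_l\le k/M}\varphi_l=\Phi_k\qquad(0\le k\le M). \tag{3.8}
$$
Each $\varphi_l$ is bounded by $C$ and supported within $1/L$ of $\xi_l$. Its derivatives of order $k\le3$ are $O(L^k)$. Hence
$$
\sum_l\|(t-\xi_l)\varphi_l\|\le CL^{-1/2}=CM^{-3},\qquad\sum_l\|\varphi_l\|_{H^3}\le CL^4=CM^{24}. \tag{3.9}
$$

Define
$$
u_l=\mathcal U\varphi_l,\quad E_l=E_*+\eta^3\xi_l,\quad\mathcal R=\{E_*+\eta^3k/M:0\le k\le M\},\quad d=\frac{\eta^3}{8M}.
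$$
For large $M$, property (a) of Definition 2.1 holds with $Q=M^{92}$. By (3.6) and (3.9),
$$
\sum_l\|(P-E_l)u_l\|\le C\eta^3(M^{-3}+M^{-6})\le\frac d{M+1},
$$
which is (b).

By (3.5) and (3.9), $\sum_l\|u_l-\mathcal U_0\varphi_l\|\le CM^{-6}$. Together with (3.8), Lemma 3.2 and (1.3), this gives
$$
\Bigl\|\sum_lu_l\Bigr\|\le C,\qquad\Bigl\|\max_{R\in\mathcal R}\Bigl|\sum_{E_l\le R}u_l\Bigr|\Bigr\|_{2,\infty}\ge c\log M .
$$
Dividing all the $u_l$ by a fixed constant larger than $1$ gives (c) and preserves (a) and (b). ∎

## 4 Conical crossings

In this section we prove Proposition 2.3. Let $\mu_0$, $b_0$ and $V$ be as in Definition 1.5.

### 4.1 The first excited level

For $\mu\in\mathfrak g_2^*$, consider the following operator on $\mathbb R^r$:
$$
P_\mu=-\sum_{j=1}^r\Bigl(\partial_{x_j}+\frac i2(J_\mu x)_j\Bigr)^2=-\Delta+\frac14|J_\mu x|^2-i(J_\mu x)\cdot\nabla .
$$
Write $|J_\mu|=(-J_\mu^2)^{1/2}$. The dot denotes the bilinear product on $\mathbb C^r$.

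**Lemma 4.1.** *Suppose that $J_\mu$ is invertible and that $iJ_\mu v=bv$ with $b>0$. Then*
$$
\psi_{\mu,v}(x)=(v\cdot x)\exp\Bigl(-\frac14\,x\cdot|J_\mu|x\Bigr)
$$
*is a Schwartz function, and $P_\mu\psi_{\mu,v}=(\frac12\operatorname{tr}|J_\mu|+2b)\,\psi_{\mu,v}$.*

*Proof.* Since $|J_\mu|v=bv$, differentiation gives
$$
\Bigl(-\Delta+\frac14|J_\mu x|^2\Bigr)\psi_{\mu,v}=\Bigl(\frac12\operatorname{tr}|J_\mu|+b\Bigr)\psi_{\mu,v}.
$$
The field $(J_\mu x)\cdot\nabla$ annihilates the Gaussian, because $|J_\mu|J_\mu$ is skew-symmetric. Finally, $-i(J_\mu x)\cdot v=x\cdot iJ_\mu v=b\,(v\cdot x)$. ∎

Put $E_*=\frac12\operatorname{tr}|J_{\mu_0}|+2b_0>0$.

**Lemma 4.2.** *There are $\nu_1,\nu_2\in\mathfrak g_2^*$ and a nonzero $\psi\in\mathcal S(\mathbb R^r)$ with the following property. Let $0<\epsilon<1$, and let $m\in\mathbb Z^2$ satisfy $|m_2|<\epsilon m_1$. For all sufficiently small $\kappa>0$, the operator $P_\mu$ with $\mu=\mu_0+\kappa(m_1\nu_1+m_2\nu_2)$ has a Schwartz eigenfunction $\psi_m$, with eigenvalue $E_m$, such that*
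$$
\|\psi_m-\psi\|\le C\epsilon,\qquad E_m=E_*+2\kappa(|m|-m_1)+O_m(\kappa^2). \tag{4.1}
$$

*Proof.* Let $T(\mu)$ be the compression of $iJ_\mu$ to $V$. The range of $T$ has dimension at least three and contains $T(\mu_0)=b_0I$. It therefore contains a plane of traceless Hermitian matrices. In a suitable orthonormal basis $v_1,v_2$ of $V$, there are then $\nu_1',\nu_2'$ with
$$
T(\nu_1')=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad T(\nu_2')=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
Put $\nu_i=\nu_i'+c_i\mu_0$, with real $c_i$ to be chosen. The larger eigenvalue of $T(m_1\nu_1+m_2\nu_2)$ is simple and equals
$$
\beta_m=|m|+b_0(c_1m_1+c_2m_2).
$$
Its eigenvector is $\cos(\vartheta/2)v_1+\sin(\vartheta/2)v_2$, where $\vartheta=\arctan(m_2/m_1)$. This vector is within $\epsilon$ of $v_1$.

By first-order perturbation theory for Hermitian matrices [Kat, Chapter II], $iJ_\mu$ has an eigenvalue $b_0+\kappa\beta_m+O_m(\kappa^2)$, with a unit eigenvector converging to this vector as $\kappa\downarrow0$. Let $\psi_m$ be the corresponding eigenfunction from Lemma 4.1. The first estimate in (4.1) holds with $\psi=\psi_{\mu_0,v_1}$.

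The function $\frac12\operatorname{tr}|J_\mu|$ is smooth near $\mu_0$ and homogeneous of degree one. Let $\ell_i$ be its derivative at $\mu_0$ in the direction $\nu_i'$. Then
$$
E_m=E_*+\kappa\Bigl(2|m|+\sum_{i=1}^2m_i(\ell_i+c_iE_*)\Bigr)+O_m(\kappa^2).
$$
Choose $c_1,c_2$ so that $\ell_1+c_1E_*=-2$ and $\ell_2+c_2E_*=0$. ∎

### 4.2 Placing the Haar system in the band

*Proof of Proposition 2.3.* Let $K$ be a large integer and $M=2^K-1$. For $1\le j\le M$, set
$$
\Omega_j=\Bigl\{m\in\mathbb Z^2:\ \bigl||m|-m_1-j\bigr|<\tfrac18,\ \ |m_2|<m_1/M\Bigr\}.
$$
These sets are disjoint. Each contains a translate of every finite subset of $\mathbb Z^2$. Indeed, suppose that $m$ stays at bounded distance from $(n,\lfloor\sqrt{2jn}\rfloor)$ as $n\to\infty$. Then $m_2/m_1\to0$, and
$$
|m|-m_1=\frac{m_2^2}{|m|+m_1}\longrightarrow j .
$$
Let $p_1,\dots,p_M$ be the trigonometric polynomials given by Lemma A.1 for these sets.

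On $Y=\mathbb R^r\times\mathbb T^2$, define
$$
A_j=\partial_{x_j}+\frac12\Bigl(i(J_{\mu_0}x)_j+\kappa(J_{\nu_1}x)_j\,\partial_{\theta_1}+\kappa(J_{\nu_2}x)_j\,\partial_{\theta_2}\Bigr).
$$
With $X=[X_j,X_k]$, we have
$$
[A_j,A_k]=i\mu_0(X)+\kappa\nu_1(X)\partial_{\theta_1}+\kappa\nu_2(X)\partial_{\theta_2}.
$$
This operator depends linearly on $X$ and commutes with every $A_i$. So the $A_j$ form a model. On functions $e^{im\cdot\theta}u(x)$, the operator $P$ acts as $P_\mu$ with $\mu=\mu_0+\kappa(m_1\nu_1+m_2\nu_2)$.

Apply Lemma 4.2, with $\epsilon=1/M$, to the finitely many frequencies of $p_1,\dots,p_M$. For $m$ in the spectrum of $p_j$, let
$$
u_m(x,\theta)=\widehat{p_j}(m)\,e^{im\cdot\theta}\,\psi_m(x).
$$
Then $Pu_m=E_mu_m$, so (b) holds. Put
$$
R_k=E_*+2\kappa(k+\tfrac12)\quad(0\le k\le M),\qquad\mathcal R=\{R_0,\dots,R_M\},\qquad d=\kappa/2 .
$$
Fix $\kappa$ small. By (4.1), the energies coming from $p_j$ lie in $[R_{j-1}+d,R_j-d]$. Thus (a) holds for some finite $Q$.

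Parseval's identity in $\theta$, together with (4.1) and (A.1), gives for each $k$
$$
\Bigl\|\sum_{E_m\le R_k}u_m-\psi(x)\sum_{j\le k}p_j(\theta)\Bigr\|\le\frac{C\sqrt K}{M}.
$$
The pointwise maximum of these errors therefore has norm at most $C\sqrt{K/M}\le C$. Since $|\psi|\ge c$ on a fixed set of positive measure, (A.1) and (1.3) yield
$$
\Bigl\|\sum_mu_m\Bigr\|\le C\sqrt K,\qquad\Bigl\|\max_{R\in\mathcal R}\Bigl|\sum_{E_m\le R}u_m\Bigr|\Bigr\|_{2,\infty}\ge cK .
$$
After division by $C\sqrt K$, we have a system with $\Lambda=c\sqrt K$. ∎

## Appendix A. A classical tree construction

The following lemma is a variant of the construction in [Kar]. We include its short proof. The torus $\mathbb T^2$ carries its probability measure.

**Lemma A.1.** *Let $K$ be large and $M=2^K-1$. Suppose that each of the sets $\Omega_1,\dots,\Omega_M\subset\mathbb Z^2$ contains a translate of every finite subset of $\mathbb Z^2$. Then there are trigonometric polynomials $p_j$, with spectrum in $\Omega_j$, such that*
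$$
\sum_j\|p_j\|^2\le4K,\qquad\Bigl\|\max_k\Bigl|\sum_{j\le k}p_j\Bigr|\Bigr\|_{2,\infty}\ge cK. \tag{A.1}
$$

*Proof.* Order the words of length at most $K$ in the letters $-,+$ so that the words beginning with $v-$ precede $v$ and the words beginning with $v+$ follow $v$. Identify the words of length less than $K$ with $1,\dots,M$ in this order.

We construct sets $B_v$ by induction on the length of $v$, starting from $B_\emptyset=\mathbb T^2$. Given $B_v$, choose a trigonometric polynomial $q_v$ with $\|q_v-\mathbf 1_{B_v}\|\le1/M$. The set $\Omega_v$ contains infinitely many translates of the spectrum of $q_v$. By the Riemann–Lebesgue lemma, we can choose $m_v$ so that $p_v=e^{im_v\cdot\theta}q_v$ has spectrum in $\Omega_v$ and
$$
\int_{B_v}|\cos(m_v\cdot\theta)|\,d\theta\ge\int_{B_v}\cos^2(m_v\cdot\theta)\,d\theta\ge\frac{|B_v|}3 .
$$
Set $B_{v+}=B_v\cap\{\cos(m_v\cdot\theta)>0\}$ and $B_{v-}=B_v\setminus B_{v+}$.

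Let $g_v=e^{im_v\cdot\theta}\mathbf 1_{B_v}$. The sets of each generation partition $\mathbb T^2$. Hence $\sum_v\|g_v\|^2=K$, and by construction $\sum_v\|p_v-g_v\|\le1$. This gives the first bound in (A.1).

The function $\Gamma=\sum_v|\operatorname{Re}g_v|$ is bounded by $K$ and has mean at least $K/3$. So $\Gamma>K/6$ on a set of measure at least $1/6$. Given $\theta$, let $\omega$ be the word of length $K$ with $\theta\in B_\omega$. Only the proper prefixes $v$ of $\omega$ have $g_v(\theta)\ne0$. Such a prefix precedes $\omega$ exactly when $\operatorname{Re}g_v(\theta)>0$. If $k$ is the number of words of length less than $K$ that precede $\omega$, then
$$
\Gamma(\theta)=\operatorname{Re}\Bigl(2\sum_{j\le k}g_j(\theta)-\sum_{j\le M}g_j(\theta)\Bigr)\le3\max_{k'}\Bigl|\sum_{j\le k'}g_j(\theta)\Bigr| .
$$
This proves the second bound in (A.1) for the functions $g_j$. By (1.3), it holds for the $p_j$ as well. ∎
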